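\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Ub}{\overline{U}}
\newcommand{\cqfd}{\hfill$\square$\par\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemme}{Lemma}
\newtheorem{defi}{Definition}
\newtheorem{remarka}{Remark}

\title{$BV$ solutions with large data for genuinely nonlinear $2\times2$ systems of conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study solutions of arbitrary amplitude to strictly hyperbolic $2\times2$ systems with two genuinely nonlinear fields, a convex entropy and classical shock curves. For the $BV$ solutions of the local theory, we prove that a bound on the amplitude implies a bound on the variation. The $1/t$ decay of Glimm and Lax holds in the $L^{1+\alpha}$ mean in time, for some $\alpha>0$, with a constant that depends only on the range of the solution. We deduce that every measurable initial datum with values in a compact invariant region has a global entropy solution in $BV_{loc}$. Its variation can concentrate only on a closed set of dimension less than one. The proof combines the cubic estimate for the Riemann invariants with a porosity argument.
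\end{abstract}

\tableofcontents

\section{Introduction}

We consider the Cauchy problem
\begin{equation}\label{sys}
\p_tU+\p_xF(U)=0,\qquad U(0,\cdot)=U_0,
\end{equation}
where $U$ takes values in an open set $\Omega\subset\R^2$ and $F$ is smooth. For an entropy pair $(\eta,q)$ we write
\begin{align*}
\eta(U|V)&=\eta(U)-\eta(V)-\nabla\eta(V)(U-V),\\
q(U|V)&=q(U)-q(V)-\nabla\eta(V)(F(U)-F(V)).
\end{align*}
We make three assumptions, none of which is a smallness condition.
\begin{itemize}
\item[(H1)] The eigenvalues satisfy $\lambda_1<0<\lambda_2$. The Riemann invariants $(w,z)$, with $\nabla w\cdot r_2=\nabla z\cdot r_1=0$, map $\Omega$ diffeomorphically onto a product of intervals. Both fields are genuinely nonlinear: $\p_w\lambda_1>0$ and $\p_z\lambda_2>0$.
\item[(H2)] There is an entropy pair $(\eta,q)$ with $D^2\eta>0$ and $\eta(U|V)>0$ for $U\ne V$.
\item[(H3)] Fix a right state $V$. The left states joined to $V$ by a discontinuity of speed $s\ge0$ that satisfies the entropy inequality for $\eta$ form a smooth curve $s\mapsto S(s)$, which starts from $V$ at $s=\lambda_2(V)$. Along it,
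$$\lambda_2(V)<s<\lambda_2(S(s)),\qquad \frac{d}{ds}\eta(V|S(s))>0.$$
The symmetric property holds for speeds $s\le0$.
\end{itemize}
Assumption (H3) contains the conditions of Lax and Liu, and says that faster shocks are stronger. Conditions of this kind are used in \cite{LV,KV}.

\paragraph{Examples}
\begin{itemize}
\item The system $\p_tv-\p_xu=0$, $\p_tu+\p_xp(v)=0$ with $p'<0<p''$ satisfies (H1)--(H3) on any compact set away from the vacuum, once $p$ is suitably modified outside it.
\item Let $F=\nabla\big((u_1^3+u_2^3)/6+g\big)$ near the square $[-2,-1]\times[1,2]$, with $\p_1\p_2g=0$ on the boundary. The assumptions hold for instance when $g$ is small, and the square is then an invariant region. In general this is not a Temple system.
\end{itemize}

Glimm \cite{Gl} solved \eqref{sys} for data of small variation. Glimm and Lax \cite{GL} (see also \cite{BCM}) treated data that are only small in $L^\infty$, and obtained
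\begin{equation}\label{GL}
TV(U(t);I)\le C\,(1+|I|/t)
\end{equation}
for every interval $I$. The uniqueness of their solutions is studied in \cite{BMV,CFK}. Haspot and Junca \cite{HJ} proposed to go beyond Glimm's theorem in the fractional spaces $BV^s$. When one field is linearly degenerate, they proved existence for data small in $BV^{1/3}\times L^\infty$. The exponent is optimal \cite{BCGJ}, and comes from the cubic jump of one Riemann invariant across a shock of the other family. In all these works the amplitude is small.

For large amplitudes, global bounds on the variation are known for special systems, such as those of \cite{Ni,Ba,NS,BG}. In general, large $BV$ data give only local solutions \cite{Sc,BC2,Le}. Waves may be reflected between large shocks and amplified each time. The variation can blow up for $3\times3$ systems \cite{Je}, and for approximate solutions of isentropic gas dynamics with bounded amplitude \cite{BCZ}. Whether it can be controlled is one of the questions of \cite[Section 4]{Br2}. Compensated compactness \cite{DiP} gives global solutions in invariant regions, but no estimate of their variation. Recent work provides a Liouville theorem and strong traces for these solutions \cite{AMT,Ta}.

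We prove that \eqref{GL} remains true, in the mean in time, at any amplitude. We do not try to control the repeated reflections. We show instead that they take up too little room to matter.

The first step concerns a solution that is close in $L^1$ to a constant or to a single shock. At a well chosen time, its profile has small mean oscillation at \emph{every} scale. Starting from such a profile, the cubic estimate propagates \eqref{GL} from each scale to the next. The case of constants gives regularity outside a set of finite length. This is not enough, since a Whitney covering of the complement loses a logarithm. The second step shows that, in every square where much entropy is dissipated, a fixed fraction of the dissipation takes place in a regular region. The irregular set is then porous, and the logarithm disappears.

Our blow-up arguments follow \cite{DOW}. Porosity is used in the same way for the Mumford--Shah functional in \cite{DF}. The control of a shock by a shifted relative entropy comes from \cite{LV,KV}.

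\section{Presentation of the results}\label{sec:res}

Throughout, $\K$ is a compact convex subset of $\Omega$. We fix a compact rectangle $\mathcal R\subset\Omega$, in the coordinates $(w,z)$, containing a neighbourhood of $\K$ and the arcs of shock curves that join points of this neighbourhood. An entropy $\phi$ is called convex if $\phi(U|V)\ge0$ on $\mathcal R^2$. An \emph{entropy solution} is a weak solution that satisfies the entropy inequality for all convex entropies. For a Cauchy problem, the inequality includes the initial datum.

After a dilation of $x$, all wave speeds and the ratio $|q(U|V)|/\eta(U|V)$ are less than $1/2$ on $\mathcal R$. A \emph{trapezoid} has a horizontal base, and sides that move inwards with speed $1$. We denote by $Q_\rho(P)$ the open square of centre $P$ and half side $\rho$, and by $Q^-_\rho(P)$ its lower half.

We recall the local theory. An \emph{elementary wave} $\Ub$ is a function of $x$ which is either constant, or a shock $(U_l,U_r)$ located at $0$. Its speed is denoted by $m$. By \cite{BC1} for constants and \cite{BC2} for shocks (see also \cite{Le}), there is an $L^1$-Lipschitz semigroup of entropy solutions, consistent with Lax's Riemann solver, whose domain contains all functions $\Ub(\cdot-y)+Z$ with $Z\in L^1$ and $TV Z\le\vartheta(\Ub)$. For a single shock, the stability assumption of \cite{BC2} is the transversality checked in Section \ref{sec:lax}. Restrictions of these functions to intervals are called \emph{tame}.

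A solution is \emph{standard} if it is continuous in time with values in $L^1_{loc}$, if each profile is tame near every point, and if the solution is given by the semigroup in a small triangle above that point. By the error formula \cite[Theorem 2.9]{Br}, a standard solution is determined in a trapezoid by its profile on the base. Moreover, a limit of front tracking approximations, or of standard solutions, is standard if they are tame on intervals of a fixed length.

\begin{defi}
An entropy solution is \emph{regular} if the variation of its profiles is locally bounded and if, in each trapezoid, it coincides with any standard solution that has the same profile on the base.
\end{defi}

Standard solutions are regular, and so are the local solutions with large $BV$ data of \cite{BC2}. In the next two theorems we assume (H1)--(H3). The constants $\alpha>0$ and $C$ depend only on the system and on $\K$.

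\begin{theorem}[The amplitude controls the variation]\label{T1}
Every regular solution with values in $\K$, defined on $(T-2\rho,T)\times(x_0-2\rho,x_0+2\rho)$, satisfies
\begin{equation}\label{main}
\frac1\rho\int_{T-\rho}^{T}TV\big(U(t);[x_0-\rho,x_0+\rho]\big)^{1+\alpha}\,dt\le C.
\end{equation}
\end{theorem}

We call $\K$ an \emph{invariant region} if it is also a rectangle in the coordinates $(w,z)$, and is preserved by Lax's Riemann solver; see \cite{CCS,Ho}.

\begin{theorem}[Existence in $BV_{loc}$ for large data]\label{T2}
Let $\K$ be an invariant region. For every measurable $U_0:\R\to\K$, problem \eqref{sys} has a global entropy solution with values in $\K$ such that
$$\left(\frac1t\int_t^{2t}TV(U(\tau);I)^{1+\alpha}\,d\tau\right)^{\frac1{1+\alpha}}\le C\left(1+\frac{|I|}t\right)$$
for all $t>0$ and all intervals $I$. In particular $U\in BV_{loc}((0,\infty)\times\R)$. Outside a closed subset of $(0,\infty)\times\R$ of Hausdorff dimension at most $1-\alpha$, the variation of the profiles is locally bounded.
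\end{theorem}

The proof also extends the theorem of Glimm and Lax to some data of large amplitude, with neither (H3) nor an invariant region.

\begin{theorem}[Data of small mean oscillation]\label{T3}
Assume (H1) and (H2). If $U_0:\R\to\K$ has a sufficiently small $BMO$ seminorm, depending on $\K$, then \eqref{sys} has a global entropy solution satisfying \eqref{GL}.
\end{theorem}

\begin{remarka}
The constant in \eqref{main} does not involve the initial variation, and $T$ may be the maximal time of existence. Thus, if a regular solution stays in $\K$, its local variation belongs to $L^{1+\alpha}$ up to any blow-up time.
\end{remarka}

\begin{remarka}
We do not prove that the variation is bounded at every time. Theorem \ref{T2} constructs one solution. It claims neither uniqueness nor the regularity of all bounded entropy solutions. The exponent $\alpha$ is obtained by compactness.
\end{remarka}

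Section \ref{sec:ent} collects the tools based on entropies, and Section \ref{sec:wft} the front tracking estimates. In Section \ref{sec:flat} we continue profiles of small mean oscillation. Theorem \ref{T1} is proved in Section \ref{sec:bv}, and Theorems \ref{T2} and \ref{T3} in Section \ref{sec:ex}.

\section{Entropy dissipation and stability of a shock}\label{sec:ent}

The dissipation of an entropy solution is the measure $\mu=-\p_t\eta(U)-\p_xq(U)\ge0$. For any smooth entropy pair $(\phi,\psi)$, the entropies $C_\phi\eta\pm\phi$ are convex if $C_\phi$ is large. Hence
$$|\p_t\phi(U)+\p_x\psi(U)|\le C_\phi\,\mu.$$
Profiles are defined at every time by weak continuity.

For a constant $V$, the pair $(\eta(\cdot|V),q(\cdot|V))$ has the same dissipation $\mu$. This relative entropy inequality has three consequences. The $L^2$ distance to a constant is propagated in trapezoids. One has $\mu(Q_\rho)\le C\rho$ for interior squares. Finally, $\mu$ is small inside a region where $U$ is close to a constant in $L^1$.

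We use three known results, all valid under (H1) and (H2). The last two are from recent preprints.
\begin{itemize}
\item[(C)] \cite{DiP} A sequence with values in $\mathcal R$, for which the production of each smooth entropy is bounded in the space of measures, is precompact in $L^1_{loc}$.
\item[(L)] \cite[Theorem 1.2]{AMT} A solution $\R^2\to\mathcal R$ that conserves all smooth entropies is constant.
\item[(T)] \cite{Ta} Let $U$ be an entropy solution and $x=X(t)$ a Lipschitz curve. For almost every $t$ there are states $U_\pm(t)$ such that the mean of $|U-U_\pm(t)|$, over the part of $Q_\rho(t,X(t))$ on the corresponding side of the curve, tends to $0$ with $\rho$.
\end{itemize}
A \emph{blow-up} of $U$ at $P$ is a limit in $L^1_{loc}$ of $U(P+\rho_n\,\cdot)$ with $\rho_n\to0$.

\begin{lemme}\label{Lclose}
Fix constants $C_\phi$ and $\e>0$. There is $M$ with the following property. Let $Z:Q_M(0)\to\K$ be weakly continuous in time, and satisfy $|\p_t\phi(Z)+\p_x\psi(Z)|\le C_\phi\Lambda$ for all entropy pairs, where $\Lambda$ is a measure of mass at most $1/M$. Then there is a constant $V$ with $\|Z(t)-V\|_{L^2(-1,1)}\le\e$ for $|t|\le1$.
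\end{lemme}
{\bf Proof:} Take a sequence of counterexamples with $M\to\infty$. By (C) and (L), a subsequence converges in $L^1_{loc}$ to a constant. The relative entropy inequality, with error $\Lambda$, then gives convergence of the profiles, uniformly for $|t|\le1$. \cqfd

We say that $U$ \emph{has one-sided limits} if, along every Lipschitz curve $X$ and for almost every $t$, the profile $U(t)$ has essential limits $U_\pm(t)$ at $X(t)$. Regular solutions have this property.

\begin{lemme}\label{Lshock}
Let $\Ub$ be a shock and $R\ge3$. Let $U$ be an entropy solution with one-sided limits on $\{0<t<1,\ |x|<R-t\}$, whose initial datum satisfies $\|U(0)-\Ub\|_{L^2}\le\e\le1$. There is a Lipschitz curve $X$ with $X(0)=0$ such that
$$\sup_t\|U(t)-\Ub(\cdot-X(t))\|^2_{L^2}+\mu(\{x\ne X(t)\})\le C\e,$$
$$\int_0^1\big(|U_--U_l|^2+|U_+-U_r|^2+|X'-m|^2\big)\,dt\le C\e.$$
\end{lemme}
{\bf Proof:} By symmetry we take a 2-shock. Put $\lambda_r=\lambda_2(U_r)$ and $G_l(U,s)=q(U|U_l)-s\,\eta(U|U_l)$, and define $G_r$ in the same way. Let $S$ be the shock curve with right state $U_r$, and let $g(s)=G_l(S(s),s)$. Differentiating the Rankine--Hugoniot relation gives
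\begin{equation}\label{RH}
(DF(S)-s)S'=S-U_r,
\end{equation}
and therefore $g'(s)=\eta(U_r|S(s))-\eta(U_r|U_l)$. By (H3), $g$ is strictly convex, with $g(m)=g'(m)=0$ and $g''(m)>0$. In particular $G_l(U_r,\lambda_r)=g(\lambda_r)>0$. Fix a small $\kappa>0$ such that $G_l(U_r,\lambda_r+\kappa)>0$.

Choose $d>0$ such that $|U-U_r|\le2d$ implies
$$\lambda_2(U)\le\lambda_r+\kappa/2,\qquad q(U|U_r)\le(\lambda_r+\kappa/2)\,\eta(U|U_r).$$
Let $f$ be continuous, with values in $[\lambda_r+\kappa,1]$, equal to $\lambda_r+\kappa$ for $|U-U_r|\le d$ and to $1$ for $|U-U_r|\ge2d$. Mollify $f(U)$ in $x$, solve $X'=f(U)$ and pass to the limit. We obtain a curve for which $X'$ lies between $f(U_-)$ and $f(U_+)$ at almost every time.

If $U_-=U_+$, then $X'=f(U_+)$. Otherwise $(U_-,U_+)$ is a 2-shock of speed $X'\in[\lambda_r+\kappa,1/2]$, so one of its states is within $2d$ of $U_r$. This state is not $U_-$, because $X'<\lambda_2(U_-)$. In both cases
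\begin{equation}\label{right}
G_r(U_+,X')\le-\tfrac\kappa2\,\eta(U_+|U_r).
\end{equation}
We also have
\begin{equation}\label{left}
-G_l(U_-,X')\le-c\big(|U_--U_l|^2+|X'-m|^2\big)+C|U_+-U_r|.
\end{equation}
It is enough to check this for $U_+$ close to $U_r$. If there is no jump, it follows from the choice of $\kappa$. If there is a shock, the implicit function theorem gives $U_-=S(X')+O(|U_+-U_r|)$, and we use $g(s)\ge c(s-m)^2$.

The left sides of \eqref{right} and \eqref{left} are the boundary terms in the balances of $\eta(U|U_r)$ on $\{x>X\}$ and of $\eta(U|U_l)$ on $\{x<X\}$. The first balance bounds all the terms on the right of the curve by $C\e^2$. In particular $\int|U_+-U_r|\,dt\le C\e$, and the second balance gives the remaining terms. \cqfd

\section{Wave front tracking near a constant or a shock}\label{sec:wft}

In this section $\Ub$ is a constant or a 2-shock. The case of a 1-shock is symmetric.

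\subsection{Lax curves and interactions}\label{sec:lax}

The strength $\sigma$ of a 1-wave is the jump of $w$, and that of a 2-wave is the jump of $z$. It is positive for rarefactions. Across a small wave the other invariant jumps by $O(|\sigma|^3)$.

When two small fronts meet, we call \emph{defect} of a family its outgoing strength minus the sum of its incoming strengths. The defects are
$$O\big(|\sigma'\sigma''|(\sigma'^2+\sigma''^2)\big)\quad\text{or}\quad O\big(|\sigma'\sigma''|(|\sigma'|+|\sigma''|)\big),$$
according as the two fronts belong to different families or to the same one; see \cite{BC1} or \cite[Lemma 2.1]{BMV}.

For a large shock, write $S-U_r=a_1r_1+a_2r_2$ in an eigenbasis at $S$ which is orthonormal for $D^2\eta$. By \eqref{RH},
$$\frac d{ds}\eta(U_r|S)=\frac{a_2^2}{\lambda_2-s}-\frac{a_1^2}{s-\lambda_1}.$$
So (H3) gives $a_2\neq0$, and $S'$ is transversal to $r_1$. Hence, for shocks near $\Ub$, the value of $w$ on the left is a Lipschitz function of the three other invariants. A small front of strength $\sigma$ that hits the shock is absorbed, and a 1-wave of strength $O(|\sigma|)$ is emitted to the left.

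\subsection{Estimates with small amplitude and bounded variation}

The constants in $O(\cdot)$ depend only on $\Ub$, and only on $\K$ if $\Ub$ is constant. Those in $O_*(\cdot)$ may also depend on the parameters $B$, $L$, $R$ below.

\begin{lemme}\label{Lstep}
Let $B,L,R\ge1$, and let $\delta$ be small depending on them. Let $Z_0$ vanish outside $[-R,R]$ and satisfy
\begin{equation}\label{H}
|Z_0|\le\delta,\qquad TV(Z_0;J)\le B(|J|+\delta)\quad\text{for all intervals }J.
\end{equation}
There are a standard solution $W$ on $[0,L]\times\R$, with datum $\Ub+Z_0$, and a Lipschitz curve $Y$ such that $Z(t)=W(t)-\Ub(\cdot-Y(t))$ has the following properties.
\begin{itemize}
\item[(a)] $Z=O(\delta)$ and $TV(Z(t);J)=O_*(|J|+\delta)$.
\item[(b)] If $\Ub$ is constant, the positive variations of $w(W(1))$ and $z(W(1))$ on $J$ are $O(|J|)+O_*(\delta^2)$.
\item[(c)] Let $\Ub$ be a shock and $L\ge L_0(\Ub)$. Assume that, on $\{|x|\ge2\}$, \eqref{H} holds with constants $B_1\ge1$ and $\delta_1\le\delta$. Then, on $\{|x-Y(L)|\le6\}$,
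$$Z(L)=O(\delta_1)+O_*(\delta^2),\qquad TV(Z(L);J)=O(LB_1)\,(|J|+\delta).$$
\end{itemize}
\end{lemme}
{\bf Proof:} We sample $Z_0$ on a grid of mesh $1/\nu$ and solve the Riemann problems. Shocks move with the Rankine--Hugoniot speed. Rarefactions are split into fronts of strength at most $1/\nu$, each moving with the characteristic speed of its right state. At later interactions a rarefaction is split only if its strength exceeds $2/\nu$. We perturb the speeds slightly so that fronts meet two at a time. Two rarefaction fronts of one family never meet. The large front, if there is one, is $Y$.

In the constant case the small fronts form two classes, one for each family. In the shock case they form four classes, according to the family and to the side of $Y$. The 1-fronts on the left are \emph{outgoing}, and the other three classes are \emph{incoming}. We assume that $|Z|\le C_1\delta$ up to the current time. We shall recover this bound with $C_1$ depending only on $\Ub$.

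\subsubsection*{Control of the defects}
Let $E$ be the sum of the absolute values of the defects so far, and let $B_*=O_*(1)$ be the initial strength of the small fronts. Incoming waves are created only by defects. Outgoing ones are created by defects or by the absorption of incoming ones. Hence the total strength at any time is $O(B_*+E)$, and so are the strengths created, cancelled and absorbed.

Consider the potential $\sum|\sigma'\sigma''|$, over the pairs made of a 2-front on the left of a 1-front. It shows that the sum of $|\sigma'\sigma''|$ over all crossings is $O((B_*+E)^2)$. The defects at crossings are $O(\delta^2)$ times this sum. When a shock meets a rarefaction of its family, the defects are $O(\delta^2)$ times the cancelled strength. When two small shocks merge, they are bounded by a multiple of the increase of $\sum|\sigma|^3$, the sum being over small shocks. This sum is always $O(\delta^2(B_*+E))$, and so is its total decrease. Thus $E=O(\delta^2(1+B_*+E)^2)$, and by induction on the interactions
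$$E=O_*(\delta^2).$$

\subsubsection*{Propagation of each class}
The fronts of one class have speeds within $O(\delta)$ of a constant $\lambda$. Given an interval $J$ at time $t$, follow it backwards with speed $\lambda$, widening it at a rate $O(\delta)$. No front of the class enters the region so obtained, except by emission from $Y$. If the region does not meet $Y$, it ends at time $0$ in a \emph{source} interval of length $|J|+O(\delta L)$. The strength of the class in $J$ is then at most its strength in the source plus $E$.

Next, sum the signed strengths of the class between $x$ and infinity, on the side away from $Y$. Up to a constant and to cubic jumps of total size $O_*(\delta^2)$, this sum is the corresponding Riemann invariant. Interactions remove values of the sum, or insert intermediate ones, up to the defects. So the values of the invariant on $J$ are within $O_*(\delta^2)$ of the convex hull of its values on the source.

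For the outgoing class, the region may meet $Y$, during a time $O(|J|+\delta L)$. The strengths and the values of $w$ emitted during that time are controlled by those of the incoming classes, by Section \ref{sec:lax}. Their sources have total length $O(|J|+\delta L)$. This proves (a), and closes the assumption on $|Z|$.

In (c), the outgoing waves near $Y(L)$ were emitted after time $L-O(1)$. The incoming classes approach $Y$ at a positive relative speed. So for $L\ge L_0$ all the sources lie in $\{|x|\ge2\}$, and (c) follows.

\subsubsection*{The number of interactions is finite}
We use an argument in the spirit of \cite{AC}. Each splitting uses at least $1/\nu$ of newly created strength, so there are finitely many splittings. Suppose that interactions accumulate at some time. Close to that time the number of fronts is constant, and each interaction produces a 1-front on the left and a 2-front on the right. Number the fronts in order, and take a maximal run of consecutive gaps that close infinitely often. All these gaps tend to $0$. But the first front of the run is eventually always a 1-front, and the last one a 2-front, so their distance increases. This is a contradiction.

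By (a), the approximations are tame on intervals of a fixed length. As $\nu\to\infty$ they converge to a standard solution $W$.

\subsubsection*{Spreading of the rarefactions}
We prove (b) for $z$. Take finitely many disjoint intervals $(x_j,y_j)\subset J$ on which $z(W(1))$ increases by $a_j>0$. Below, $o(1)$ refers to $\nu\to\infty$.

Call a 2-rarefaction front \emph{old} if it can be traced back to time $0$ through rarefaction fronts. The other rarefaction fronts have total strength at most $E$. Let $X_j\le X_j'$ be the first and last old fronts in $(x_j,y_j)$, traced backwards. Intervals with no old front contribute $O_*(\delta^2)$ to $\sum a_j$, and we discard them. Let $\Delta_j$ denote the difference between the values on the right of $X'_j$ and on the left of $X_j$.

Going backwards, the signed strength of the 2-fronts in $[X_j,X_j']$ can decrease only through defects. Indeed, cancellations and splittings at the two ends can only make it larger. The defects located on one traced front add up to $o(1)$. Therefore, for $0<t<1$,
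\begin{equation}\label{dz}
\sum_j\Delta_jz(t)\ge\sum_ja_j-O_*(\delta^2)-o(1).
\end{equation}

Let $D_j=X_j'-X_j$ and $\ell(U)=\nabla w(\Ub)(U-\Ub)$. With coefficients evaluated at $\Ub$,
\begin{align*}
D_j'&=\p_z\lambda_2\,\Delta_jz+\p_w\lambda_2\,\Delta_jw+O(\delta|\Delta_jU|)+o(1),\\
\frac d{dt}\int_{X_j}^{X_j'}\ell\,dx&=(\lambda_2-\lambda_1)\,\Delta_jw+O(\delta|\Delta_jU|)+o(1).
\end{align*}
The second line is the conservation law for $\ell$. We eliminate $\Delta_jw$, integrate over $[0,1]$ and sum over $j$. We have $\ell=O(\delta)$, $D_j(0)\ge0$ and $\sum D_j(1)\le|J|$. By (a), $\sum|\Delta_jU|=O_*(|J|+\delta)$. With \eqref{dz} and $\p_z\lambda_2>0$, we obtain
$$\sum_ja_j\le O(|J|)+O_*(\delta)(|J|+\delta)+O_*(\delta^2).$$
This gives (b) for small $\delta$. \cqfd

\section{Continuation of flat profiles}\label{sec:flat}

\begin{defi}
A function $W$ is \emph{$\e$-flat} on $I$ if $\int_J|W-W_J|^2\le\e^2|J|$ for every interval $J\subset I$, where $W_J$ is its mean on $J$. For a constant $\Ub$, we also call this $(\Ub,\e)$-flat. For a shock $\Ub$, the function is \emph{$(\Ub,\e)$-flat} if, for some $y$ in the closed middle quarter of $I$, the two functions
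$$W\,{\bf 1}_{x<y}+U_l\,{\bf 1}_{x>y}\qquad\text{and}\qquad U_r\,{\bf 1}_{x<y}+W\,{\bf 1}_{x>y}$$
are $\e$-flat.
\end{defi}

These conditions are closed under weak convergence. The results of this section hold for any $\K$, and we also apply them to a slightly larger set.

\begin{lemme}\label{Lflat}
Let $\Ub$ be an elementary wave, $\e>0$ and $-1/16<a<b<0$. There is $\e'>0$ with the following property. Let $U$ be an entropy solution on $Q_1^-(0)$ with values in $\K$, having one-sided limits if $\Ub$ is a shock. If $\iint|U-\Ub(x-mt)|<\e'$, then $U(t_0)$ is $(\Ub,\e)$-flat on $(-1/2,1/2)$ for some $t_0\in[a,b]$.
\end{lemme}
{\bf Proof:} Let $\Ub$ be constant. On a slightly smaller rectangle, $\mu$ has small mass. Apply the weak type maximal inequality to its projection on the time axis. We find $t_0\in[a,b]$ such that the strip $|t-t_0|<\rho$ has mass at most $\e''\rho$ for \emph{every} $\rho$, where $\e''\to0$ with $\e'$. Lemma \ref{Lclose}, rescaled, gives the required bound for all intervals shorter than a length that depends only on $\e$ and $b$. For longer intervals we use that $U(t_0)$ is close to $\Ub$ in $L^2$.

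If $\Ub$ is a shock, we apply Lemma \ref{Lshock} from a suitable time in $(-1/8,-1/16)$. Consider the function equal to $U$ on the left of $X$ and to $U_l$ on its right. Its entropy productions are dominated by the restriction of $\mu$ to $\{x<X\}$, plus the density $|U_--U_l|$ on the curve. This measure is small. The same holds on the other side. We apply the first argument to both functions, with the same $t_0$, and take $y=X(t_0)$. \cqfd

\begin{prop}\label{Pconst}
There are $C_0$ and $B_0$ and, for each small $\delta$, a number $\e>0$ with the following property. If $W_0:(-1,1)\to\K$ is $\e$-flat and of bounded variation, it has a standard continuation $W$ on $\{0\le t\le1/(4C_0),\ |x|<1-C_0t\}$. For $t>0$ and $|J|\le10t$,
\begin{equation}\label{A}
\mathop{\rm osc}_JW(t)\le\delta,\qquad TV(W(t);J)\le B_0(|J|/t+\delta).
\end{equation}
\end{prop}
{\bf Proof:} The jumps of $W_0$ are $O(\e)$, so its variation on short enough intervals is $O(\e)$. The theory for small variation gives $W$ and \eqref{A} for small times.

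Assume that $W$ is constructed up to time $\rho$, where \eqref{A} holds. On each interval of length $10\rho$, extend the profile by one of its values and apply Lemma \ref{Lstep}, rescaled by $\rho$, with $L=1$. This continues $W$ up to time $2\rho$.

By the relative entropy inequality from time $0$, on each interval of length $22\rho$ the profile $W(2\rho)$ is within $O(\e)$, in quadratic mean, of a mean value of $W_0$. Suppose that one of its Riemann invariants deviates from that value by $a$ at some point, with $a\ge C_*\delta^2$ for a large $C_*$. By (b), the deviation stays above $a/2$ on a length $ca\rho$ on one side of the point. Hence $a^3=O(\e^2)$, and the oscillation is $O(\e^{2/3})+O_*(\delta^2)$.

The variation is at most twice the positive variation plus the oscillation. So
$$TV(W(2\rho);J)\le C|J|/\rho+O(\e^{2/3})+O_*(\delta^2),$$
where $C$ does not depend on $B_0$. We take $B_0=2C$, then $\delta$ small, then $\e$ small. Then \eqref{A} holds at time $2\rho$, on an interval shortened by $O(\rho)$. Every time is of the form $2^k\rho$ with $\rho$ arbitrarily small. \cqfd

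The rest of the paper rests on two properties that an entropy solution may have. They concern every half square $Q^-_\rho(P)$ in its domain, and the conclusions hold in the part of the stated square that lies in the domain.
\begin{itemize}
\item[(R1)] If $\iint_{Q^-_\rho(P)}|U-\Ub|<\e(\delta)\rho^2$ for a constant $\Ub$, then in $Q_{c\rho}(P)$
$$|U-\Ub|\le\delta,\qquad TV(U(t);J)\le C(|J|/\rho+\delta).$$
Here $\delta>0$ is arbitrary, and $c$, $C$ do not depend on it.
\item[(R2)] If $\Ub$ is a shock and $\iint_{Q^-_\rho(P)}|U-\Ub(x-x_P-m(t-t_P))|<\e(\Ub)\rho^2$, then the profiles have variation at most $C(\Ub)$ in $Q_{c(\Ub)\rho}(P)$.
\end{itemize}

Regular solutions satisfy (R1). Indeed, take $\rho=1$ and $P=0$. Choose the window $[a,b]$ of Lemma \ref{Lflat} so close to $0$ that the region of Proposition \ref{Pconst}, placed above $\{t_0\}\times(-1/2,1/2)$, contains a fixed square around $0$. The solution is standard there, and \eqref{A} gives the conclusion.

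\begin{prop}\label{Pshock}
For each shock $\Ub$ there are $\e,c_1>0$ and $C$ with the following property. If $W_0:(-1,1)\to\K$ is $(\Ub,\e)$-flat and of bounded variation, it has a standard continuation $W$ on $\{0\le t\le c_1,\ |x|\le1/2-t\}$. It satisfies $TV(W(t);J)\le C$ for $|J|\le t$, and $W(t)$ is tame on intervals of length $t/C$.
\end{prop}
{\bf Proof:} We translate so that $y=0$. Proposition \ref{Pconst}, applied on each side of $0$, gives the solution and the estimates for $|x|>C_0t$. Let $L=L_0(\Ub)$. We prove the following statement by induction on dyadic scales $\rho$. The solution exists up to time $L\rho$, at which it has a large jump at a point $Y$, and $Z=W(L\rho)-\Ub(\cdot-Y)$ satisfies
\begin{equation}\label{layer}
|Z|\le\delta,\qquad TV(Z;J)\le B(|J|/\rho+\delta)\qquad\text{on }\{|x-Y|\le3\rho\}.
\end{equation}
For small $\rho$ this follows from the local theory near $\Ub$, if $\e\ll\delta$.

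Assume the statement for $\rho$. By flatness, $W_0$ is within $O(\e)$ of $\Ub$ in quadratic mean on every interval centred at $0$. By Lemma \ref{Lshock}, $W$ is close to $\Ub(x-mt)$ in the mean on $\{t<L\rho,\ |x|<5C_0L\rho\}$. The solution $W$ is regular, so we can apply (R1) in half squares of size $\rho/4$. At time $L\rho$, for $|x-mL\rho|\ge\rho$ and $|x|\le4C_0L\rho$, the profile is then within $\delta_1$ of $U_l$ or $U_r$, and has variation at most $B_1(|J|/\rho+\delta_1)$. Here $B_1$ is fixed, and $\delta_1$ is as small as we wish if $\e$ is small. In particular $|Y-mL\rho|\le\rho$.

We apply Lemma \ref{Lstep}, rescaled by $\rho$, to the profile on $\{|x|\le4C_0L\rho\}$, extended by $U_l$ and $U_r$. It continues $W$ up to time $2L\rho$. We choose $B$ as a large multiple of $LB_1$, then $\delta$ small, then $\delta_1\ll\delta$, and finally $\e$. Part (c) then gives \eqref{layer} at scale $2\rho$. Part (a) gives the stated bounds. \cqfd

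Lemma \ref{Lflat} and Proposition \ref{Pshock} show, in the same way as above, that regular solutions satisfy (R2).

\section{The amplitude controls the variation}\label{sec:bv}

Fix a choice of the constants in (R1) and (R2). Let $\Sc$ be the class of entropy solutions with values in $\K$ that satisfy both properties. It is invariant under translations and dilations. It is closed under convergence in $L^1_{loc}$, because the hypotheses are strict inequalities. We prove \eqref{main} for every $U\in\Sc$, which implies Theorem \ref{T1}.

By Lemma \ref{Lclose} and (R1), a solution in $\Sc$ is continuous outside the support of $\mu$.

\subsubsection*{Solutions without dissipation in the past}

\begin{lemme}\label{Lanc}
Let $U\in\Sc$ have no dissipation in $D=\{t<0\}$ or in $D=\{|x|<-t\}$. Then, in $D$, $w$ and $z$ are nonincreasing functions of $x$ along every line with $|dx/dt|>1/2$, including the horizontal ones.
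\end{lemme}
{\bf Proof:} We treat $z$. A Goursat problem gives entropy pairs $(\phi_\xi,\psi_\xi)$, smooth in $\xi$, with $\phi_\xi>0$ and $\psi_\xi=\lambda_2\phi_\xi$ on $\{z=\xi\}$; see \cite{PT}. Since $\p_z\psi_\xi=\lambda_2\p_z\phi_\xi$,
\begin{equation}\label{flux}
\lambda_2\phi_\xi-\psi_\xi=(z-\xi)\big(\phi_\xi\,\p_z\lambda_2+O(z-\xi)\big).
\end{equation}

Average $(\phi_\xi,\psi_\xi){\bf 1}_{z>\xi}$ against a smooth weight supported in a short interval of values of $\xi$. We get a smooth entropy pair that vanishes below this interval. Near it, the entropy is nonnegative and the ratio of flux to entropy is close to $\lambda_2$. This entropy is conserved. So, in a small backward cone around the 2-characteristic direction, the value of $z$ at the vertex does not exceed its maximum on the base. We iterate and let the size and the aperture of the cones tend to $0$. From each point we obtain a backward 2-characteristic on which $z$ is at least its value at that point. With ${\bf 1}_{z<\xi}$ we obtain one on which $z$ is at most this value. These curves stay in $D$ for all earlier times.

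Suppose that $z$ fails to be nonincreasing on a horizontal segment. Then there are $a>0$ and arbitrarily close points $x<y$ of the segment with $z(y)-z(x)\ge a(y-x)$. Take $\xi$ between the two values, and backward characteristics $X$ from $x$ and $Y$ from $y$ on which $z\le z(x)$ and $z\ge z(y)$ respectively. They cannot meet. Let $I(t)=\int_X^Y\phi_\xi(U)\,dx$.

Fix a duration $\tau$. By uniform continuity on compact sets, $z$ is close to $\xi$ between the two curves as long as $Y-X$ is small. Then $I$ is comparable to $Y-X$, and \eqref{flux} gives $I'\ge c\,(z(y)-z(x))$. So $I$ decreases backwards, and $Y-X$ does stay small if $y-x$ is small. We get $c\tau a(y-x)\le C(y-x)$, which is absurd for large $\tau$.

For two points on another line, follow one of the two backward characteristics from the later point down to the time of the earlier one. \cqfd

\subsubsection*{The dissipation reaches a regular region}

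Fix $\delta$ in (R1). Call a square in the domain \emph{favourable} if the hypothesis of (R1) or of (R2) holds in its lower half. This is an open condition on the solution and on the centre.

\begin{lemme}\label{Lfav}
If $U\in\Sc$ and $\mu\ne0$, some favourable square is centred at a point of $\Sigma={\rm supp}\,\mu$.
\end{lemme}
{\bf Proof:} Call a solution in $\Sc$ \emph{exceptional} if it contradicts the lemma. For such a solution, Lemma \ref{Lclose} gives $\mu(Q_\rho(P))\ge c\rho$ for $P\in\Sigma$ and small $\rho$. Dissipation measures converge weakly when solutions converge in $L^1_{loc}$. So a blow-up at a point of $\Sigma$ is again exceptional, and the origin belongs to its set $\Sigma$. A single shock is not exceptional. By (T), we deduce:
\begin{equation}\label{null}
\text{a Lipschitz curve }x=X(t)\text{ meets }\Sigma\text{ only at a null set of times.}
\end{equation}

We claim that some $P\in\Sigma$ is isolated in $\Sigma\cap\{|x-x_P|\le t_P-t\}$. Suppose not. Starting from a point of $\Sigma$, consider the finite chains in $\Sigma$ whose steps go back in time by at most $h$ and satisfy $|\Delta x|<2|\Delta t|$. They go back by a fixed amount of time, independent of $h$. Otherwise a lowest limit point of the chains would belong to $\Sigma$, and the chains could be continued below it. Letting $h\to0$, we find a Lipschitz curve in $\Sigma$, against \eqref{null}.

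A blow-up at $P$ has no dissipation in $\{|x|<-t\}$. By Lemma \ref{Lanc}, it has limits $U_l$ and $U_r$ at the origin along the left and right rays $|x|=-3t/4$, and these satisfy $w_l\ge w_r$ and $z_l\ge z_r$. We blow up again at the origin. The rays are faster than all waves, so the relative entropy inequality shows that the new solution equals $U_l$ or $U_r$ in the region determined by each ray. For $t>0$ it therefore solves the Riemann problem $(U_l,U_r)$. We have $U_l\ne U_r$, since otherwise it would be constant, by monotonicity between the rays. We still call it $U$.

Let $b$ be the least Lipschitz curve with $b(0)=0$ and $\lambda_2(U_r)\le b'\le1/2$ on whose right $U=U_r$. Suppose that $b'>\lambda_2(U_r)$ on a set of positive measure. By \eqref{null}, this occurs at a point $(t,b(t))\notin\Sigma$. Near this point $U$ is continuous, so $q(U|U_r)\le s\,\eta(U|U_r)$ for some $s\in(\lambda_2(U_r),b'(t))$. Hence, for a short time, $U=U_r$ on the right of the line of speed $s$ issued from the point. This contradicts the minimality of $b$. So $U=U_r$ for $x>\lambda_2(U_r)t$, and similarly $U=U_l$ for $x<\lambda_1(U_l)t$.

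Let $U_*$ be the state with invariants $(w_r,z_l)$, and let $G(U,s)=q(U|U_*)-s\,\eta(U|U_*)$. The relative entropy inequality between the two lines gives
$$0\le G(U_l,\lambda_1(U_l))-G(U_r,\lambda_2(U_r)).$$
Along an integral curve of $r_i$, we have $dG(U,\lambda_i(U))=-\eta(U|U_*)\,d\lambda_i$. From $U_*$ to $U_l$ the speed $\lambda_1$ increases, and from $U_*$ to $U_r$ the speed $\lambda_2$ decreases. At least one of these arcs is not a point. The right side is therefore negative, which is a contradiction. \cqfd

\subsubsection*{Porosity of the irregular set}

By scaling, let $U\in\Sc$ be defined on $(-2,0)\times(-2,2)$, and put $D=[-1,0]\times[-1,1]$. Let $K$ be a large constant. For $P$ near $D$ with $t_P\le0$, let $r(P)$ be the supremum of the $\rho\le1/2$ such that the profiles have variation at most $K$ in $Q_\rho(P)\cap\{t<0\}$. The function $r$ is 1-Lipschitz for the supremum norm. Let $\bar\mu$ be the sum of $\mu$ and of the length measure on $\{t=0\}$. It satisfies $\bar\mu(Q_\rho)\le C\rho$.

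By Lemma \ref{Lclose} and (R1), there are $A\ge1$ and $c>0$ such that, for small $\rho$,
\begin{equation}\label{dens}
r(P)<\rho\quad\Longrightarrow\quad\bar\mu(Q_{A\rho}(P))\ge c\rho.
\end{equation}

\begin{lemme}\label{Lpor}
One can choose $K$ and $c'\in(0,1)$, independent of $U$, with the following property. If $\bar\mu(Q_{A\rho}(P))\ge c\rho$, then $Q_{3A\rho}(P)$ contains a square $Q'$ such that $\bar\mu(Q')\ge c'\rho$ and $r\ge c'\rho$ on $Q'$.
\end{lemme}
{\bf Proof:} Otherwise we rescale counterexamples, with $K=n$ and $c'=1/n$, to solutions $U_n$ on $Q_3(0)\cap\{t<T_n\}$. Along a subsequence, $U_n\to U\in\Sc$ and $T_n\to T\in[0,\infty]$.

If $T>2$, the limit has nonzero dissipation in $Q_2(0)$. Lemma \ref{Lfav} gives a favourable square centred on its support. This square is favourable for $U_n$ when $n$ is large. By (R1) or (R2), a smaller concentric square contradicts the choice of $U_n$.

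Let $T\le2$. The dissipation of $U$ is locally finite up to the line $t=T$, and gives it no mass. So at almost every point of this line, the blow-ups have no dissipation in the lower half plane. By Lemma \ref{Lanc}, their invariants are monotone in $x$. They have a monotone trace on the line, and they are continuous up to the line at the continuity points of the trace. Hence $U$ satisfies the hypothesis of (R1) in some half square with centre $(T,x_0)$, $|x_0|<1$. So does $U_n$, with centre $(T_n,x_0)$. The square given by (R1) contains a fixed length of the top line, and we have a contradiction again. \cqfd

\subsubsection*{End of the proof of Theorem \ref{T1}}

Let $G_\rho$ be the set of points with $r<\rho$ at distance less than $\rho$ from $D$. Take a maximal family of disjoint squares $Q_{3A\rho}(P_i)$ with $P_i\in G_\rho$, and let $N_\rho$ be their number. The doubled squares cover $G_\rho$. By \eqref{dens} and Lemma \ref{Lpor}, each square contains a mass $c'\rho$ of $G_{4A\rho}\setminus G_{c'\rho}$. Hence
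$$\bar\mu(G_{c'\rho})\le\bar\mu(G_\rho)\le C\rho N_\rho\le C'\big(\bar\mu(G_{4A\rho})-\bar\mu(G_{c'\rho})\big).$$
So $\bar\mu(G_{c'\rho})\le\frac{C'}{1+C'}\,\bar\mu(G_{4A\rho})$. By iteration there is $\alpha\in(0,1/2)$ such that
$$\bar\mu(G_\rho)\le C\rho^{2\alpha},\qquad N_\rho\le C\rho^{2\alpha-1}.$$
The closed set $\{r=0\}$ thus has dimension at most $1-2\alpha$, and almost every horizontal line avoids it.

Let $n_k(t)$ be the number of dyadic intervals of length $2^{-k}$ in $[-1,1]$ that meet $G_{2^{2-k}}$ at time $t$. On a line that avoids $\{r=0\}$, a Whitney covering gives
$$TV(U(t);[-1,1])\le CK\Big(1+\sum_kn_k(t)\Big).$$
We have $\int_{-1}^0n_k\,dt\le C2^{-2\alpha k}$ and $n_k\le2^{k+1}$. So $\int_{-1}^0n_k^{1+\alpha}\,dt\le C2^{-\alpha k}$, and the series converges in $L^{1+\alpha}(-1,0)$. This proves \eqref{main}. \cqfd

\section{Existence for large data}\label{sec:ex}

\subsubsection*{Flat profiles of infinite variation}

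Propositions \ref{Pconst} and \ref{Pshock} remain true without the assumption of bounded variation, if $\e$ is divided by a fixed constant. The continuation is then standard for $t>0$. We need this in a form that allows several intervals at once.

Let a profile be flat on finitely many intervals, and of bounded variation on a finite union $H$ of closed intervals. Outside $H$, replace it by its means on the cells of a partition with lengths between $h$ and $2h$. We include among the partition points the ends of all these intervals and the points $y$. Adjacent means differ by $O(\e)$, and the profile has one-sided limits at the ends of $H$ from inside. So, for small $h$, the new profile is $O(\e)$-flat on the same intervals.

It has standard continuations above these intervals. By uniqueness they agree with each other, and with any standard solution given on trapezoids based in $H$. The estimates do not depend on $h$. Letting $h\to0$ along a subsequence, we obtain continuations of the original profile with the same compatibility and the same estimates.

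For Theorem \ref{T3}, we apply this to $U_0$ on $(-R,R)$ and let $R\to\infty$. The bounds \eqref{A} give compactness and \eqref{GL}. \cqfd

\subsubsection*{Gluing with a solution given by compensated compactness}

From now on $\K$ is an invariant region. Standard solutions with data in $\K$ stay in $\K$, since their front tracking approximations do. By vanishing viscosity \cite{CCS,DiP}, every measurable datum with values in $\K$ has a global entropy solution with values in $\K$.

\begin{lemme}\label{Lglue}
Let $W_0:\R\to\K$ be measurable, and let $\mathcal D$ be a finite union of closed trapezoids based on $\{t=t_1\}$. Let $W$ be an entropy solution on $\mathcal D$ with datum $W_0$, standard for $t>t_1$. There is a global entropy solution with datum $W_0$ at time $t_1$, and with values in $\K$, that equals $W$ on $\mathcal D$.
\end{lemme}
{\bf Proof:} Cut time into steps $[t_k,t_{k+1}]$ of length $O(h)$, with $O(1/h)$ steps per unit time, including the tops of the trapezoids among the $t_k$. In each step, solve the Cauchy problem from the current profile, and replace the result by $W$ inside $\mathcal D$. We obtain an entropy solution away from the sides of $\mathcal D$. On the sides, each entropy production has a bounded density, the jump of the weak normal traces. By (C), these functions are precompact as $h\to0$. It remains to show that the densities tend to $0$ in $L^1$.

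The sides move inwards faster than all waves. So, in all but $O(1)$ steps, a side lies in the region determined by an interval of length $O(h)$ contained in $\mathcal D$ at time $t_k$. Let $\omega_k$ be the oscillation of $W(t_k)$ on this interval. By the relative entropy inequality, both solutions are within $O(\omega_k)$ of one constant, in quadratic mean, on the segments parallel and close to the side. The step therefore contributes $O(h\omega_k)$.

The profiles of $W$ have one-sided limits for $t>t_1$. So the time integral of the oscillation over such intervals tends to $0$ with $h$. We can thus choose the $t_k$ so that $h\sum\omega_k\to0$. \cqfd

\subsubsection*{Selection of a solution in $\Sc$}

The proofs of (R1) and (R2) for regular solutions associate a \emph{test} with each half square and each value of $\delta$, or each shock $\Ub$. The test consists of a closed window of times, an interval, and a flatness condition on this interval. It has two properties.
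\begin{itemize}
\item[(i)] If the hypothesis of (R1) or (R2) holds, the profile passes the test at some time of the window. For (R2) this requires one-sided limits.
\item[(ii)] Suppose that the profile passes the test at a time $t_0$ of the window, and that the solution equals its standard continuation in a certain trapezoid above $t_0$. Then the hypothesis implies the conclusion.
\end{itemize}
Up to a change of constants, it is enough to verify (R1) and (R2) for countably many tests. We take rational half squares and $\delta=1/j$. We also take countably many shocks, chosen so that every shock is within $\e(\Ub)/4$ of one of them, $\Ub$, in $L^1(Q_1^-(0))$.

Given finitely many tests, we proceed as follows. Start with any entropy solution. Follow it until the first time when an unused test is passed in its window. This time exists, if any test is passed, because flatness is weakly closed. At that time, reserve the trapezoids of all the unused tests that are passed, and fill them with the standard continuations constructed above. These agree with the trapezoids reserved at earlier times. Continue by Lemma \ref{Lglue}, keeping all the reserved trapezoids, and repeat. After finitely many steps we have an entropy solution for which (ii) applies to every test that it passes.

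We use this procedure twice. First, start from any time $t_1$, profile and reserved trapezoids as in Lemma \ref{Lglue}. Apply the procedure to the first $n$ tests for (R1) whose half squares lie after $t_1$, and let $n\to\infty$. By (i), (ii) and (C), a limit satisfies (R1) after $t_1$. So the solution in Lemma \ref{Lglue} can be chosen with property (R1).

Such a solution has one-sided limits. Indeed, at a time $t$ where (T) holds, apply (R1) at the points $(t,X(t)\pm d)$, in half squares of size a small multiple of $d$, and let $d\to0$.

Second, start from $U_0$ and apply the procedure to the first $n$ tests of both kinds, always continuing with solutions that satisfy (R1). The result is a finite concatenation of such solutions, so it has one-sided limits. Hence (i) and (ii) apply to all $n$ tests. As $n\to\infty$, a subsequence converges to an entropy solution of \eqref{sys} that belongs to $\Sc$.

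By Section \ref{sec:bv}, this solution satisfies \eqref{main} and the bound on the dimension of its irregular set. Covering $I$ by intervals of length $2t$ gives the decay estimate. The equation bounds $\p_tU$ by $\p_xU$ as measures, so $U\in BV_{loc}((0,\infty)\times\R)$. Theorem \ref{T2} is proved. \cqfd

\end{document}
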